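\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\pt}{\partial}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\cW}{\mathcal W}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\jz}{\langle z\rangle}
\newcommand{\tv}{\widetilde v}
\DeclareMathOperator{\dv}{div}
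\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{The inviscid limit of Navier-Stokes equations for tangentially
analytic data on bounded and exterior domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Nguyen and Nguyen \cite{NNext} proved the inviscid limit outside a disk for
data that are analytic near the boundary in both the angular and the radial
variable. We remove the analyticity in the normal variable, whose necessity was
left open in \cite{BNNT}, and we treat every bounded or exterior domain with
compact analytic boundary, in every dimension $d\ge2$. The data need not satisfy
the no-slip condition or decay at infinity. We justify the Prandtl expansion for
the velocity and its gradient, and obtain the sharp rate $\nu^{1/4}$ in $L^2$.
We also show that the remaining analyticity assumption is needed for this
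expansion: outside a disk, perturbations that are small in every tangential
Gevrey class change the vorticity at leading order in a time that tends to zero
with the viscosity.
\end{abstract}

\section{Introduction}

Let $\Omega\subset\RR^d$, $d\ge2$, be a bounded or exterior domain whose
boundary $\Gamma$ is compact and real analytic, and let $n$ be the inward unit
normal. We study the no-slip problem
\begin{equation}\label{NS}
\pt_tu^\nu+u^\nu\cdot\nabla u^\nu+\nabla p^\nu=\nu\Delta u^\nu,\qquad
\dv u^\nu=0,\qquad u^\nu|_\Gamma=0
\end{equation}
as $\nu\to0$. The expected limit solves the Euler equations
\begin{equation}\label{Euler}
\pt_tu^E+u^E\cdot\nabla u^E+\nabla p^E=0,\qquad \dv u^E=0,\qquad
u^E\cdot n|_\Gamma=0 .
\end{equation}
The Euler flow slips along $\Gamma$, and the mismatch is carried by a thin layer
of large vorticity. By a theorem of Kato \cite{Kato}, convergence in $L^2$ is
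equivalent to the vanishing of the dissipation in a strip of width $\nu$.
Whether this happens for all smooth data is unknown. The positive results we know
of that require no symmetry or structure assume analyticity near the wall in all
directions. We show that the tangential directions suffice.

\subsection{Previous results}

\noindent\underline{The half-space.}
Sammartino and Caflisch \cite{SC} justified the Prandtl expansion for analytic
data; see \cite{WWZ} for an energy proof and \cite{NN} for a direct proof of the
inviscid limit. Maekawa \cite{Mae} treated vorticity supported away from the
wall, and Fei, Tao and Zhang \cite{FTZ} did so in three dimensions. Kukavica,
Vicol and Wang \cite{KVW} proved the inviscid limit for data analytic only near
the wall. This was extended to three dimensions in \cite{Wang} and to the
expansion in \cite{KNVW}. These last works need analyticity with respect to
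$y\pt_y$, where $y$ is the distance to the wall; the persistence of such classes
under the Euler flow is studied in \cite{IKS}. Concave layers are stable under
Gevrey perturbations \cite{GMM1,GMM2}. In the opposite direction, Grenier
\cite{Gre} and Grenier and Nguyen \cite{GN} showed that perturbations of size
$\nu^N$ can destroy the expansion.

\medskip\noindent\underline{Bounded domains.}
In two dimensions, Wang and Wang \cite{WW} obtained the expansion in an analytic
setting. Bardos, Nguyen, Nguyen and Titi \cite{BNNT} proved the inviscid limit
for $H^5$ data analytic near an analytic boundary curve. They observe that
normal analyticity is not needed for the Prandtl equation \cite{LCS}, and that it
is unknown whether it can be dropped for the Navier-Stokes equations
\cite[Section 1.3]{BNNT}.

\medskip\noindent\underline{Exterior domains.}
A result for the exterior of a disk was announced in \cite{CS}. In that domain,
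Nguyen and Nguyen \cite{NNext} proved the inviscid limit and the bound
$C(\nu t)^{-1/2}$ for the vorticity on the boundary, for data analytic in both
variables near the circle. We know of no such result for general obstacles, or
for curved boundaries in three dimensions without symmetry.

\subsection{Boundary layer formulation}

Put $\eps=\sqrt\nu$. Fix a small $\delta>0$ and write the points within distance
$4\delta$ of $\Gamma$ as $x+yn(x)$, with $(x,y)\in\Gamma\times[0,4\delta]$. The
volume element is $\mu(x,y)\,dS\,dy$, with $\mu(x,0)=1$. The operators
$\nabla_\Gamma$, $\dv_\Gamma$ and the covariant derivative $\nabla_v$ of $\Gamma$
act on $x$. We fix a smooth cutoff $\chi(y)$, supported in $[0,\delta)$ and equal
to $1$ near $0$.

With $U^E=u^E|_\Gamma$, the Prandtl corrector is a tangent field $u^P(t,x,z)$,
$z>0$, which decays as $z\to\infty$ and solves
\begin{equation}\label{Prandtl}
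\begin{gathered}
\pt_tu^P+\nabla_{U^E+u^P}u^P+\nabla_{u^P}U^E
-\Big(z\dv_\Gamma U^E+\int_0^z\dv_\Gamma u^P\Big)\pt_zu^P=\pt_z^2u^P,\\
u^P|_{z=0}=-U^E .
\end{gathered}
\end{equation}
A tangent profile $v(x,z)$ generates a divergence-free field on $\Omega$, given in
the coordinates $(x,y)$ by
\begin{equation}\label{Beps}
B_\eps v=\mu^{-1}\Big(\chi v+\eps\chi'\Psi
-\eps\chi(\dv_\Gamma\Psi)\,\pt_y\Big)\Big|_{z=y/\eps},
\qquad \Psi=\int_0^zv\,dz' .
\end{equation}

\subsection{Main results}

For small $\rho>0$, let $\Gamma_\rho\subset\CC^d$ be the part of the local
complexification of $\Gamma$ on which $|\operatorname{Im}x|<\rho$.

\begin{definition}
A function $f$ on $\Omega$ is \emph{tangentially analytic near the boundary} if,
for some $\rho_0>0$ and almost every $y\in(0,4\delta)$, the function
$f(\cdot,y)$ extends holomorphically to $\Gamma_{\rho_0}$, and
\[
\int_0^{4\delta}\sup_{x\in\Gamma_{\rho_0}}|f(x,y)|\,dy<\infty .
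\]
\end{definition}

In the next theorem the main case is $v_0=w_0=0$. The two additional terms allow
the data to carry a boundary layer of their own.

\begin{theorem}\label{main}
Let $m>d/2+2$, and choose $q\in(d,\infty)$ with $d/2-d/q<m-3$. Consider the data
\begin{equation}\label{data}
u^\nu(0)=u_0+B_\eps v_0+\eps w_0
\end{equation}
under the following assumptions.
\begin{itemize}
\item[(i)] The fields $u_0,w_0$ are divergence free and tangentially analytic
near the boundary, with $u_0\in L^\infty$, $\nabla u_0\in H^{m-1}$ and
$w_0\in H^m$. On $\Gamma$, $u_0\cdot n=0$ and $w_0=0$.
\item[(ii)] The profile $v_0$ is tangent to $\Gamma$, and
$x\mapsto\jz^3v_0(x,\cdot)$ extends to a bounded holomorphic map from
$\Gamma_{\rho_0}$ to $W^{2,q}(\RR_+)$.
\end{itemize}
There are $T,C>0$, depending on the data only through $\delta$, $\rho_0$ and the
norms above, with the following property. On $[0,T]$, the problems \eqref{Euler}
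and \eqref{Prandtl} have solutions with data $u_0$ and $v_0$, and for every
$0<\nu\le1$ the problem \eqref{NS}, \eqref{data} has a solution
\[
u^\nu=u^E+\chi(y)\,u^P\Big(t,x,\frac y{\sqrt\nu}\Big)+r^\nu
\]
such that, for $0<t\le T$,
\begin{equation}\label{errors}
\|r^\nu\|_{L^2}\le C\nu^{\frac12},\qquad
\|r^\nu\|_{L^\infty}\le C\nu^{\frac12-\frac1{2q}},\qquad
\sqrt{\nu t}\,\|\nabla r^\nu\|_{L^\infty}\le C\nu^{\frac18}.
\end{equation}
Moreover,
\begin{equation}\label{conseq}
\|\nabla u^\nu(t)\|_{L^\infty(\Omega)}\le \frac C{\sqrt{\nu t}},\qquad
\|(u^\nu-u^E)(t)\|_{L^2(\Omega)}
=\nu^{\frac14}\|u^P(t)\|_{L^2(\Gamma\times\RR_+)}+O(\nu^{\frac12}).
\end{equation}
\end{theorem}

The rate $\nu^{1/4}$ is thus exact whenever $u^E(t)$ does not vanish identically
on $\Gamma$. The solution $u^\nu$ is bounded and
$u^\nu-u^E\in C([0,T];L^2)\cap L^2(0,T;H^1)$. The usual energy argument shows
that it is unique in this class. If $d\le3$ and $u_0\in L^2$, every Leray-Hopf
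solution coincides with it by weak-strong uniqueness. The theorem applies, for
instance, to the impulsively started flow past any analytic body in $\RR^3$.

\begin{remark}
Outside the unit disk, the hypotheses of \cite{NNext} include
$r^2\omega_0\in H^3$, and they imply
$\sum_je^{\eps_0|j|}\|\omega_{0,j}\|_{L^1(1,1+\delta_0)}<\infty$ for the Fourier
coefficients of the vorticity. By the Biot-Savart law, these two bounds give (i)
with $m=4$. Theorem \ref{main} therefore contains the main theorem of
\cite{NNext} for data bounded in these norms, and it does not use the holomorphic
extension in $r$ assumed there. The $L^1$ norm of \cite{NNext} by itself also
admits $\nu$-dependent vorticity concentrating at the wall on other scales than
$\sqrt\nu$. We do not treat such families.
\end{remark}

It is natural to ask whether tangential analyticity can be weakened in turn. For
the expansion, the answer is no.

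\begin{theorem}\label{sharp}
Let $\Omega=\{r>1\}\subset\RR^2$. There are $U\in C_c^\infty(0,\infty)$, a
complex valued $f\in C_c^\infty(0,\infty)$ and $c,C>0$ such that the following
holds for all large integers $N$, $\nu=N^{-2}$ and $e^{-cN}\le\eta\le1/2$. Let
$\bar u^\nu$ and $u^\nu$ solve \eqref{NS} with
\[
\bar u^\nu(0)=U\Big(\frac{r-1}{\sqrt\nu}\Big)e_\theta,\qquad
u^\nu(0)=\bar u^\nu(0)+\frac\eta N\nabla^\perp
\operatorname{Re}\big(e^{iN\theta}f(N\log r)\big).
\]
Then at some time $t_\nu\le CN^{-1}\log(1/\eta)$,
\begin{equation}\label{fail}
\|u^\nu-\bar u^\nu\|_{L^\infty}\ge c\,\nu^{1/4},\qquad
\|\curl(u^\nu-\bar u^\nu)\|_{L^\infty}\ge c\,\nu^{-1/2}.
\end{equation}
\end{theorem}

Both data have the form \eqref{data} with $u_0=0$ and $v_0=Ue_\theta$, so they
have the same $u^E$ and $u^P$. If \eqref{errors} held for both, the solutions
would differ by $o(\nu^{1/4})$, since $q>2$. Now take $\eta=e^{-N/\log N}$. Then
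$t_\nu\to0$, while $\|\pt_\theta^jw_0\|_{H^m}\le C_{m,\sigma}(j!)^\sigma$ for all
$m$ and all $\sigma>1$, uniformly in $j$ and $\nu$. Hence \emph{Theorem
\ref{main} is false in every tangential Gevrey class}. The choice
$\eta=e^{-\rho N}$ shows in addition that $T$ cannot exceed a multiple of the
radius of analyticity, although $u^E$ and $u^P$ are global in this example.

Theorem \ref{sharp} does not contradict convergence in $L^2$. That question, for
data of Sobolev regularity, remains open.

\subsection{Difficulties and main ideas}

Normal analyticity enters the earlier proofs through the transport term
$u_n\pt_yu$, which is written as $(u_n/y)(y\pt_yu)$. The obstruction is already
present for the Euler equations. Constantin, Kukavica and Vicol \cite{CKV} showed
that analyticity in one direction can be lost in Eulerian variables, while it
persists in Lagrangian ones. We therefore write the \emph{Navier-Stokes}
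equations in the Lagrangian coordinates of the \emph{Euler} flow. The normal
velocity that remains is of size $\eps$, and the viscosity controls $\eps\pt_y$.

Curvature and the localization of analyticity are handled together by Angenent's
parameter trick \cite{Ang}. We compose the unknowns with tangential shifts
$\Phi_s$ supported near $\Gamma$, and let $s$ be complex. For each $s$ the linear
problem is a small perturbation of the Stokes system in $\Omega$, so maximal
regularity takes the place of the Green function bounds of \cite{NN,NNext}. A
tangential derivative near the wall becomes a derivative in $s$. It is recovered
by weighted norms of Cauchy-Kowalevski type, in the spirit of \cite{Asa,SC}.

We also use conormal derivatives as in \cite{MR}, and the description of the
Euler flow by an ordinary differential equation, which goes back to \cite{EM}.
Theorem \ref{sharp} uses Grenier's scaling and the Rayleigh instability
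\cite{Gre}. To reach exponentially small perturbations, we replace his
approximate solutions by an indefinite Lyapunov functional of the classical kind
\cite{DK}.

\section{Lagrangian equations and tangentially analytic spaces}

Fix $k<m$ with $k-3\ge d/2-d/q$. Then $k>d/2+2$ and
$H^{k-3}\subset L^2\cap L^q$. Implicit constants never depend on $\nu$, and all
radii and times are at most $1$.

\subsection{Tangential shifts}

Let $\zeta(y)$ be a cutoff supported in $[0,4\delta)$ and equal to $1$ on
$\cC=\{y<3\delta\}$. For small $s\in\RR^d$ and $x\in\Gamma$, let $\phi_s(x)$ be
the point of $\Gamma$ nearest to $x+s$. Set
\[
\Phi_s(x,y)=(\phi_{\zeta(y)s}(x),y),
\]
and $\Phi_s=\id$ for $y\ge4\delta$. These are diffeomorphisms of
$\overline\Omega$. As maps into $\CC^d$ they extend holomorphically to small
$s\in\CC^d$.

A holomorphic family $f(s)$ of functions on $\Omega$ is \emph{covariant} if
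$f(s)=f(0)\circ\Phi_s$ for real $s$. Vectors are composed componentwise. For such
a family, $\pt_{s_j}f$ is, on $\cC$, the derivative of $f$ along
$(d\phi_s)^{-1}\pt_{s_j}\phi_s$. This is clear for real $s$, and follows for
complex $s$ by continuation. At $s=0$ these fields are the tangential projections
$Z_j$ of the coordinate vectors, which span $T\Gamma$. Hence, for small $s$,
\begin{equation}\label{cov}
\nabla_\Gamma f=\kappa(s,x)\,\pt_sf\qquad\text{on }\cC,
\end{equation}
with a matrix $\kappa$ that is smooth in $x$ and holomorphic in $s$.

\begin{lemma}\label{lem-data}
The maps $s\mapsto u_0\circ\Phi_s-u_0$ and $s\mapsto w_0\circ\Phi_s$ extend to
bounded holomorphic maps from a ball of $\CC^d$ into $H^k(\Omega)$.
\end{lemma}

\begin{proof}
Let $f(s)$ be $u_0\circ\Phi_s-u_0$ or $w_0\circ\Phi_s-w_0$, extended to $\RR^d$ by
Stein's operator. It is holomorphic and bounded in $L^1$ on a complex ball, and
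bounded in $H^m$ for real $s$. Its Littlewood-Paley pieces therefore satisfy
$\|f_j(s)\|_{L^2}\lesssim2^{jd/2}$ on the ball and
$\|f_j(s)\|_{L^2}\lesssim2^{-jm}$ for real $s$. For real vectors $a,e$ with
$|e|=1$, apply the two-constants theorem to the subharmonic function
$\lambda\mapsto\log\|f_j(a+\lambda e)\|_{L^2}$ on a half-disk. This gives
$\|f_j(s)\|_{L^2}\lesssim2^{-j(m-C|\operatorname{Im}s|)}$ for small $s$. Since
$k<m$, the lemma follows.
\end{proof}

\subsection{Navier-Stokes equations in the Lagrangian variables}

Let $\cY=\{f\in L^\infty:\nabla f\in H^{k-1}\}$. The next proposition is proved
in Section \ref{sec-ell}.

\begin{proposition}\label{prop-Euler}
There are $\rho_1,T_1>0$ and a solution of \eqref{Euler} on $[0,T_1]$ with datum
$u_0$, whose flow $X$ has the following property. The family
$Y(s,t)=X(t)\circ\Phi_s$ extends to $|s|<\rho_1$, and $Y-\id$ is bounded and
holomorphic with values in $C^2([0,T_1];\cY)$.
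\end{proposition}

We write
\[
U=\pt_tY,\qquad A=(\nabla Y)^{-1},\qquad J=\det\nabla Y,\qquad M=JA .
\]
The pulled back operators are $\nabla_A=A^T\nabla$,
$\Delta_A=\nabla_A\cdot\nabla_A$ and $\dv_Aw=J^{-1}\dv(Mw)$. All dot products are
bilinear. By Piola's identity, $\dv(Mw)=\sum M_{ij}\pt_iw_j$. The field
$\varpi=(u^\nu-u^E)\circ Y$ should solve
\begin{equation}\label{NSL}
\begin{gathered}
\pt_t\varpi+\varpi\cdot\nabla_A(U+\varpi)-\nu\Delta_A(U+\varpi)+\nabla_A\pi=0,\\
\dv_A\varpi=0,\qquad\varpi|_\Gamma=-U|_\Gamma .
\end{gathered}
\end{equation}

Decrease $\rho_1$. By \eqref{cov} and the Cauchy estimates, all tangential
derivatives of $Y$ are bounded in $C^2([0,T_1];H^k(\cC))$. We can thus evaluate
$Y$ at any $x_0\in\Gamma$. Restricted to $s$ tangent to $\Gamma$ at $x_0$, the map
$s\mapsto\phi_s(x_0)$ is an analytic chart. After decreasing $\rho_1$ again, it
follows that
\begin{equation}\label{Xhol}
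x\mapsto X(\cdot,x,\cdot)\ \text{ is bounded and holomorphic from
$\Gamma_{\rho_1}$ to $C^2\big([0,T_1];W^{3,q}(0,3\delta)\big)$.}
\end{equation}

\subsection{Conormal spaces}

Let $\chi_1(y)$ be smooth, equal to $0$ for $y\le\delta$ and to $1$ for
$y\ge2\delta$. Let $Z$ range over the fields $\zeta Z_j$ and $\chi_1\pt_j$,
$1\le j\le d$, and define
\[
\|f\|_{\cW^0}=\|f\|_{L^2\cap L^q}+\sum_Z\|Zf\|_{L^2\cap L^q},\qquad
\|f\|_{\cW^j}=\sum_{i\le j}\|\nabla^if\|_{\cW^0}.
\]
Equivalently, $f\in\cW^j$ if $f$ and all $Zf$ lie in $W^{j,2}\cap W^{j,q}$. We
write $\|\cdot\|_\cC$ for the $\cW^0$ norm restricted to $\cC$. On
$\{y>2\delta\}$ the $\cW^0$ norm is that of the algebra $W^{1,2}\cap W^{1,q}$.
Coefficients are measured in the algebra $\cM$ with norm
\[
\|c\|_\cM=\|c\|_{L^\infty}+\|\nabla c\|_{L^2\cap L^q}
+\|\nabla_\Gamma c\|_{L^\infty(\cC)} .
\]
Since $Y(0,0)=\id$, the bounds on $Y$ and on its tangential derivatives give
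\begin{equation}\label{coef}
\|(A-I,\,M-I,\,\nabla A,\,\nabla M)\|_\cM\lesssim|s|+t,\qquad
\|(\pt_tM,\,\nabla U,\,J^{-1})\|_\cM+\|\Delta_AU\|_{\cW^0}\lesssim1 .
\end{equation}

\begin{lemma}
There hold
\begin{gather}
\|cf\|_{\cW^0}\lesssim\|c\|_\cM\|f\|_{\cW^0},\qquad
\|cf\|_{\cC}\lesssim\|c\|_\cM\|f\|_{\cC},\label{mult}\\
\|fg\|_\cC\lesssim\big(\|f\|_\cC+\|\pt_yf\|_\cC\big)\|g\|_\cC,\label{prod}\\
\|f\|_{\cW^1}\lesssim\|f\|_{\cW^0}^{1/2}\|f\|_{\cW^2}^{1/2},\qquad
\|f\|_{L^\infty}\lesssim\|f\|_{\cW^0}^{1-1/q}\|f\|_{\cW^1}^{1/q}.\label{interp}
\end{gather}
\end{lemma}

\begin{proof}
Since $q>d$, we have
$\|\chi_1f\|_{L^\infty}\lesssim\|\chi_1f\|_{W^{1,q}}\lesssim\|f\|_{\cW^0}$, and
likewise on $\cC$. This controls $(\chi_1\nabla c)f$ and gives \eqref{mult}. It
also controls the term $(\chi_1\pt_yf)g$ in \eqref{prod}. Next,
$W^{1,q}(\Gamma)\subset L^\infty(\Gamma)$ is an algebra, and the one-dimensional
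Gagliardo-Nirenberg inequality gives
\[
\sup_{y<3\delta}\|f(\cdot,y)\|_{W^{1,q}(\Gamma)}\lesssim
\|f\|_\cC^{1-1/q}\big(\|f\|_\cC+\|\pt_yf\|_\cC\big)^{1/q}.
\]
This yields the other terms of \eqref{prod} and the second bound in
\eqref{interp}. The first bound is the usual interpolation inequality, applied to
$f$ and $Zf$.
\end{proof}

\subsection{Analytic norms}\label{sec-norm}

The following norms will be used twice. The parameter $s$ ranges either over the
ball $\{|s|<\rho\}\subset\CC^d$ or over $\Gamma_\rho$. In the second case $|s|$
stands for $|\operatorname{Im}s|$ and $\pt_s$ for $\nabla_\Gamma$. For a Banach
space $B$, set
\[
\|F\|_{\tau,B}=\|t^{1/2}F\|_{L^{16}(0,\tau;B)},\qquad
\ell(s,t)=1-\frac{|s|}\rho-\sqrt{\frac tT},
\]
\[
[F]_B=\sup_{\ell(s,\tau)>0}\big(T\ell(s,\tau)\big)^{1/16}\|F(s)\|_{\tau,B}.
\]
Here $F$ is defined on $\{\ell>0\}$ and, for each $\tau$, is holomorphic in $s$ for
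the norm $\|\cdot\|_{\tau,B}$. We use the same bracket for nonnegative functions
of $(s,t)$. Note that $[t^{-1/2}]\le1$.

Let $B_2\subset B_1\subset B_0$ be Banach spaces whose norms satisfy
$|f|_1\lesssim|f|_0^{1/2}|f|_2^{1/2}$. Let $\EE$ be the space of families with
$f|_{t=0}=0$ and $\|f\|_\EE=[\pt_tf]_{B_0}+[f]_{B_2}<\infty$. Finally, put
\[
|f|_*=|f|_0+|\pt_sf|_0,\qquad
\cN(f)=\sup_{\ell>0}\sqrt t\,|f|_1+\big[t^{-1/2}|f|_*\big].
\]

\begin{lemma}\label{lem-gain}
Let $f\in\EE$. If a Banach norm satisfies
$\|g\|\le|g|_0^{1-\theta}|g|_2^\theta$ with $0\le\theta<7/8$, then
\begin{equation}\label{pointwise}
\|f(s,t)\|\lesssim t^{3/8-\theta}\|f\|_\EE\qquad\text{on }\{\ell>0\}.
\end{equation}
Moreover,
\begin{equation}\label{gain}
\cN(f)\lesssim\rho^{-1}T^{3/8}\|f\|_\EE .
\end{equation}
\end{lemma}

\begin{proof}
Assume $\|f\|_\EE=1$ and fix $s$. For $j\ge2$, let $h_j=2^{-j}t$, and let $f_j$ be
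the average of $f$ over $(t-2h_j,t-h_j)$. Since $T\ell(s,t-h_j)\ge h_j/2$,
H\"older's inequality gives
\[
|f_j|_2\lesssim t^{-1/2}h_j^{-1/8},\qquad
|f_{j+1}-f_j|_0\lesssim t^{-1/2}h_j^{7/8},\qquad |f_2|_0\lesssim t^{3/8}.
\]
Thus $\|f_2\|\lesssim t^{3/8-\theta}$ and
$\|f_{j+1}-f_j\|\lesssim t^{-1/2}h_j^{7/8-\theta}$. Summation proves
\eqref{pointwise}. The case $\theta=1/2$ bounds the first part of $\cN(f)$.

For the second part, fix $\tau$ with $\ell_0=\ell(s,\tau)>0$. If $G$ is supported
in $[a,\tau]$, then H\"older's inequality and the bound
$\|t^{-1/2}\|_{L^{16/15}(a,\tau)}\lesssim\tau^{-1/2}(\tau-a)^{15/16}$ give
\begin{equation}\label{hardy}
\Big\|\int_0^tG\Big\|_{L^{16}(0,\tau;B_0)}\lesssim
(\sqrt\tau-\sqrt a)\,\|G\|_{\tau,B_0}.
\end{equation}
With $a=0$ we get $[t^{-1/2}|f|_0]\lesssim\sqrt T$. By the Cauchy estimate on
disks of radius comparable to $\rho\ell(s,\tau')$,
\[
\|\pt_s\pt_tf\|_{\tau',B_0}\lesssim\rho^{-1}T^{-1/16}\ell(s,\tau')^{-17/16}.
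\]
Split $(0,\tau)$ into the intervals on which
$2^j\ell_0\le\ell(s,t)<2^{j+1}\ell_0$, $j\ge0$. On the $j$-th interval,
$\sqrt\tau-\sqrt t\le2^{j+1}\ell_0\sqrt T$. Applying \eqref{hardy} to each piece of
$\pt_s\pt_tf$, we obtain
\[
\|\pt_sf\|_{L^{16}(0,\tau;B_0)}\lesssim
\rho^{-1}\sqrt T\sum_{j\ge0}(2^jT\ell_0)^{-1/16}
\lesssim\rho^{-1}\sqrt T\,(T\ell_0)^{-1/16}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem-fix}
Let $\cN(f^0)\le K$ and $[F_0]_{B_0}\le K$. Let $\cS$ be an affine map, from a
closed linear space of families containing $F_0$ into $f^0+\EE$, with
\[
\|\cS0-f^0\|_\EE\le K,\qquad\|\cS F-\cS F'\|_\EE\le K[F-F']_{B_0}.
\]
Let $\Lambda$ be linear and $Q$ bilinear on the span of the range of $\cS$, with
values in the domain of $\cS$. Assume that at each $(s,t)$
\begin{equation}\label{structure}
|\Lambda f|_0\le K\big(t^{-1/2}|f|_*+|f|_1\big),\qquad
|Q(f,g)|_0\le K\big(|f|_1|g|_*+|f|_*|g|_1\big).
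\end{equation}
If $T\le T(K,\rho)$, the equation $f=\cS\big(F_0+\Lambda f+Q(f,f)\big)$ has a
solution with $\|f-f^0\|_\EE\le C(K)$.
\end{lemma}

\begin{proof}
By \eqref{structure}, $[\Lambda f]_{B_0}\le K\cN(f)$ and
$[Q(f,g)]_{B_0}\le2K\cN(f)\cN(g)$. Let $K'=K+2K^2+8K^4$. For small $T$,
\eqref{gain} gives $\cN(\cS F)\le2K$ on the ball $[F]_{B_0}\le K'$. Hence
$F\mapsto F_0+\Lambda\cS F+Q(\cS F,\cS F)$ preserves this ball. By \eqref{gain}
again, its Lipschitz constant is at most $C(K)\rho^{-1}T^{3/8}$.
\end{proof}

\section{The Stokes problem}

Consider, on $(0,\tau)\times\Omega$, the system
\begin{equation}\label{Stokes}
\pt_tw-\nu\Delta w+\nabla\pi=F,\qquad\dv w=\dv R,\qquad w|_\Gamma=0,\qquad
w|_{t=0}=0,
\end{equation}
where $R|_{t=0}=0$ and $R\cdot n|_\Gamma=0$. We use the following case of the
maximal regularity theorem with power weights in time, for domains with compact
smooth boundary.

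\begin{theorem}[{\cite[Theorem 7.3.1]{PS}}]\label{thm-PS}
Let $\nu=\tau=1$ and $1<r<\infty$. Whenever the right side below is finite,
\eqref{Stokes} has a unique solution $(w,\nabla\pi)$ with
\[
\|(\pt_tw,\nabla\pi)\|_{1,L^r}+\|w\|_{1,W^{2,r}}\lesssim
\|(F,\pt_tR)\|_{1,L^r}+\|\dv R\|_{1,W^{1,r}} .
\]
\end{theorem}

If the data are admissible for two exponents, the two solutions agree. This
follows by the Laplace transform from the same property of the Stokes resolvent
problem \cite[Theorem 1.2]{FS}.

\begin{proposition}\label{prop-Stokes}
Uniformly in $0<\nu,\tau\le1$, the solution of \eqref{Stokes} satisfies
\[
\|(\pt_tw,\nabla\pi)\|_{\tau,\cW^0}+\nu\|w\|_{\tau,\cW^2}\lesssim
\|(F,\pt_tR)\|_{\tau,\cW^0}+\nu\|\dv R\|_{\tau,\cW^1}.
\]
\end{proposition}

\begin{proof}
Theorem \ref{thm-PS} holds with a uniform constant on all intervals
$(0,\tau')$, $\tau'\le1$. Indeed, extend $F$ by zero, reflect $R$ about $\tau'$,
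and cut it off before time $3\tau'/2$. The derivative of the cutoff is controlled
by \eqref{hardy}. The change of time $t'=\nu t$ then gives the stated estimate with
$W^{j,2}\cap W^{j,q}$ in place of $\cW^j$.

Let $\psi_h$ be the flow of one of the fields $Z$; it preserves $\Omega$. Put
\[
T_hw=(\det\nabla\psi_h)(\nabla\psi_h)^{-1}\,w\circ\psi_h,\qquad\text{so that}\quad
\dv T_hw=(\det\nabla\psi_h)(\dv w)\circ\psi_h .
\]
The map $T_h$ preserves the boundary conditions on $w$ and $R$. Hence
$(T_hw,\pi\circ\psi_h)$ solves \eqref{Stokes} with data $T_hF+E_h$ and $T_hR$,
where
\[
|E_h|\lesssim|h|\,\big(|\nabla\pi|+\nu|w|+\nu|\nabla w|+\nu|\nabla^2w|\big)
\circ\psi_h .
\]
Apply the estimate already proved to $(T_hw-w)/h$ and let $h\to0$. The limit is
$Zw$ plus a smooth bounded matrix times $w$. This bounds $Zw$ and $\nabla Z\pi$ as
required.
\end{proof}

For fields on $\Omega$ we use Section \ref{sec-norm} with $s\in\CC^d$ and
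\begin{equation}\label{NSnorms}
|w|_0=\|w\|_{\cW^0},\qquad|w|_1=|w|_0+\eps\|w\|_{\cW^1},\qquad
|w|_2=|w|_0+\nu\|w\|_{\cW^2}.
\end{equation}
Let $w^0=w_0\circ\Phi_s$. By Lemma \ref{lem-data},
$\|w^0\|_{\cW^2}+\cN(w^0)\lesssim1$.

\begin{proposition}\label{prop-lin}
Let $\rho,T$ be small, independently of $\nu$. For every covariant $F$, the
problem
\[
\pt_tw-\nu\Delta_Aw+\nabla_A\pi=F,\qquad\dv_Aw=0,\qquad w|_\Gamma=0,\qquad
w|_{t=0}=w^0
\]
has a covariant solution $w=\cS F\in w^0+\EE$. The map $\cS$ satisfies the bounds
of Lemma \ref{lem-fix} with $K$ independent of $\nu$ and $T$.
\end{proposition}

\begin{proof}
Fix $(s,\tau)$. We have $\dv(M|_{t=0}\,w^0)=0$ for real $s$, hence for all $s$. So
$w'=w-w^0$ must solve \eqref{Stokes} with the data
\[
F+\nu\Delta_Aw^0+\nu(\Delta_A-\Delta)w'-(\nabla_A-\nabla)\pi,\qquad
R=(I-M)w'+(M|_{t=0}-M)w^0 .
\]
By Piola's identity, $\dv R$ contains no derivative of $M$. By \eqref{hardy},
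$\|w'\|_{\tau,\cW^0}\lesssim T\|\pt_tw'\|_{\tau,\cW^0}$. Thus \eqref{coef} and
\eqref{mult} bound the right side in Proposition \ref{prop-Stokes} by
\[
C\big(1+\|F\|_{\tau,\cW^0}\big)
+C(\rho+T)\big(\|(\pt_tw',\nabla\pi)\|_{\tau,\cW^0}+\nu\|w'\|_{\tau,\cW^2}\big).
\]
A Neumann series gives a unique solution, holomorphic in $s$, with the required
bounds. For real $s$, the field $w(0)\circ\Phi_s$ solves the problem with
parameter $s$. Uniqueness therefore gives covariance.
\end{proof}

\section{Elliptic estimates and the Euler flow}\label{sec-ell}

We prove Proposition \ref{prop-Euler} by solving Weber's formula
\[
\nabla Y^T\pt_tY=u_s+\nabla P,\qquad u_s:=\nabla\Phi_s^T(u_0\circ\Phi_s),
\]
as a holomorphic differential equation. By Lemma \ref{lem-data}, $u_s-u_0$ is
holomorphic in $s$ with values in $H^k$.

We need two standard facts. First, fix $\chi_0\in C_c^\infty(\Omega)$ with
integral $1$. For $F\in H^{k-1}$ and $g\in H^{k-3/2}(\Gamma)$ there is a unique
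pair $(\nabla P,c)\in H^{k-1}\times\CC$, depending boundedly on $(F,g)$, such that
\begin{equation}\label{Neu}
\int_\Omega(\nabla P+F)\cdot\nabla\psi=-\int_\Gamma g\psi-c\int_\Omega\chi_0\psi
\qquad\text{whenever }\nabla\psi\in L^2 .
\end{equation}
Indeed, $\psi=1$ forces $c=-\int_\Gamma g$, and the rest is the Lax-Milgram lemma
and regularity for the Neumann problem. The field $\nabla P+F$ has divergence
$c\chi_0$ and normal trace $g$.

Second, let $D(f_0,f_1,f_2,g)$ be the minimizer of
\[
\|V-f_0\|_{L^2}^2+\|\dv V-f_1\|_{L^2}^2+\|\curl V-f_2\|_{L^2}^2
\]
among $V\in H^1$ with $V\cdot n=g$, where $\curl$ is the exterior derivative. By
regularity for the Hodge Laplacian with absolute boundary conditions \cite{Sch},
localized if $\Omega$ is exterior, the linear map $D$ is bounded from
$(H^{j-1})^3\times H^{j-1/2}(\Gamma)$ to $H^j$ for $j\ge2$. Clearly
$V=D(V,\dv V,\curl V,V\cdot n)$.

Below, $n$ also denotes the gradient of the signed distance to $\Gamma$, extended
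holomorphically to a neighborhood of $\Gamma$ in $\CC^d$.

\begin{lemma}\label{lem-Weber}
Let $s\in\CC^d$ and $Y-\id\in\cY$ be small. There is a unique
$(\nabla P,c)\in H^{k-1}\times\CC$ such that the fields
$\cU=A^T(u_s+\nabla P)$ and $\Theta=M\cU-u_0$ satisfy $\cU\cdot n(Y)=0$ on $\Gamma$
and
\[
\int_\Omega\Theta\cdot\nabla\psi=-\int_\Gamma(\Theta\cdot n)\psi
-c\int_\Omega\chi_0\psi\qquad\text{whenever }\nabla\psi\in L^2 .
\]
The map $(s,Y)\mapsto\cU-u_0$ is bounded and holomorphic with values in $H^k$.
\end{lemma}

\begin{proof}
Since $\Theta\cdot n=\cU\cdot M^Tn$, the conditions amount to \eqref{Neu} with
\[
F=(MA^T-I)\nabla P+MA^Tu_s-u_0,\qquad g=\cU\cdot\big(M^Tn-n(Y)\big).
\]
The factors $MA^T-I$ and $M^Tn-n(Y)$ are small in the algebras $H^{k-1}(\Omega)$
and $H^{k-3/2}(\Gamma)$, and they are holomorphic in $Y$. A Neumann series gives
the solution, with $V=\cU-u_0$ holomorphic in $H^{k-1}$.

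To gain one derivative, observe that $\dv_A\cU=c\chi_0/J$ and
$\curl_A\cU=A^T(\curl u_s)A$ belong to $H^{k-1}$. Hence
\[
\dv V=(\dv-\dv_A)V+f_1,\qquad\curl V=(\curl-\curl_A)V+f_2,
\]
\[
V\cdot n=V\cdot(n-n(Y))+g_1,
\]
with $f_1,f_2\in H^{k-1}$ and $g_1=u_0\cdot(n-n(Y))\in H^{k-1/2}(\Gamma)$, all
holomorphic in $(s,Y)$. So $V'=V$ solves
\[
V'=D\big(V,\ (\dv-\dv_A)V'+f_1,\ (\curl-\curl_A)V'+f_2,\
V'\cdot(n-n(Y))+g_1\big).
\]
The right side is a contraction in $V'$ both on $H^{k-1}$ and on $H^k$. The two
fixed points coincide, so $V$ is bounded and holomorphic in $H^k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-Euler}]
By Lemma \ref{lem-Weber}, the equation $\pt_tY=\cU(s,Y)$ with $Y|_{t=0}=\Phi_s$
has a solution on a uniform time interval. It is smooth in $t$ and holomorphic in
$s$.

Let $s=0$. The solution $X$ is real, and $\pt_tX|_{t=0}=u_0$. The boundary
condition says that the signed distance of $X(t,x)$ to $\Gamma$ is constant for
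$x\in\Gamma$. Thus $X(t)$, being $C^1$-close to the identity, is a diffeomorphism
of $\overline\Omega$. Then $M^Tn$ is parallel to $n(X)$, so $\Theta\cdot n=0$ and
$c=0$. It follows that $u^E=\pt_tX\circ X^{-1}$ is divergence free and tangent to
$\Gamma$. Differentiating Weber's formula gives
$\pt_t^2X=\nabla_A(\pt_tP-\frac12|\pt_tX|^2)$, which is \eqref{Euler}.

For real $s$, a change of variables shows that $(\nabla(P\circ\Phi_s),0)$ satisfies
the conditions of Lemma \ref{lem-Weber} at $X\circ\Phi_s$. Hence $X\circ\Phi_s$
solves the equation with parameter $s$, and it equals $Y(s)$.
\end{proof}

\section{The boundary layer}

In this section $s=0$, and $x\in\Gamma_{\rho_1}$ is complex, as \eqref{Xhol}
permits.

\subsection{The Prandtl equations in the Lagrangian variables}

Let $X_0,U_0$ be the restrictions of $X,U$ to $y=0$. Put
$\mathsf n=\nabla_Ay|_{y=0}$ and $\alpha=\mathsf n\cdot\mathsf n=1+O(t)$. For a
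tangent field $v(t,x,z)$, write $\pt_v$ for the derivative along $v$ in the
variable $x$, and set
\[
\tv=\pt_vX_0,\qquad v_n=-\int_0^z\dv_\Gamma v,\qquad
\cR_0=\pt_t\tv+\pt_vU_0+\pt_v\tv+v_n\pt_z\tv-\alpha\pt_z^2\tv .
\]
The space $\CC^d$ is the direct sum of the range of $dX_0$ and $\CC\mathsf n$. We
decompose accordingly
\[
2\pt_vU_0+\nabla_\Gamma^2X_0(v,v)=dX_0\big(b_1v+b_2(v,v)\big)+c(v)\,\mathsf n .
\]
Here $b_1$ is linear, $b_2$ is bilinear, and $c(v)$ is a linear term plus a
quadratic one. Their coefficients are bounded and holomorphic in $x$. Then
$\cR_0=c(v)\mathsf n$ exactly when
\begin{equation}\label{PL}
\pt_tv-\alpha\pt_z^2v=-b_1v-\nabla_vv-v_n\pt_zv-b_2(v,v).
\end{equation}
We impose $v|_{t=0}=v_0$ and $v|_{z=0}=v_b:=-(dX_0)^{-1}U_0$.

This is \eqref{Prandtl} in other variables. For real $x$, let $j(t,x)$ be the
Jacobian of $X_0:\Gamma\to\Gamma$. Since $X$ preserves volume,
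$\pt_yX\cdot n(X_0)=1/j$ on $\Gamma$, and so $\alpha=j^2$. Define
\begin{equation}\label{uP}
u^P\big(t,X_0(t,x),z/j(t,x)\big)=\tv(t,x,z).
\end{equation}
Since $\pt_tj=j\dv_\Gamma U^E$, the derivative $\pt_t$ at fixed $(x,z)$ becomes
$\pt_t+\pt_{U^E}-z(\dv_\Gamma U^E)\pt_z$. The change of variables preserves the
volume of $\Gamma\times\RR_+$, so it sends the divergence-free field $(v,v_n)$ to
$(u^P,-\int_0^z\dv_\Gamma u^P)$. Thus \eqref{Prandtl} states that the tangential
part of $\cR_0$ vanishes.

\begin{proposition}\label{prop-Prandtl}
There are $\rho_2,T_2>0$ and a solution $v$ of \eqref{PL}, holomorphic in
$x\in\Gamma_{\rho_2}$, such that $v$ and each of its derivatives in $x$ satisfy
\begin{gather}
|v|\lesssim\jz^{-3},\qquad|\pt_zv|\lesssim t^{-1/2}\jz^{-3},\qquad
\|\jz^3\pt_zv\|_{C^{1/4}_z}\lesssim t^{-5/8},\label{v1}\\
\|\pt_zv\|_{L^2_z}\lesssim t^{-1/4},\qquad
\|(z\pt_tv,\,z\pt_z^2v)\|_{T_2,L^q_z}+\|\pt_tv\|_{T_2,L^1_z}\lesssim1,\label{v2}
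\end{gather}
uniformly in $x\in\Gamma_{\rho_2}$ and $0<t\le T_2$.
\end{proposition}

\begin{proof}
We use Section \ref{sec-norm} on $\Gamma_\rho$, $\rho=\rho_1/2$, with
$|v|_i=\|\jz^3v\|_{W^{i,q}(\RR_+)}$. The incompatibility of the data is carried
by
\[
v^0=v_0+\big(v_b-v_0|_{z=0}\big)\operatorname{erfc}\Big(\frac z{2\sqrt t}\Big).
\]
Direct computation shows that $v^0$ satisfies \eqref{v1}, \eqref{v2} and
$\cN(v^0)\lesssim1$. Since $\alpha-1=O(t)$, also
$|(\pt_t-\alpha\pt_z^2)v^0|_0\lesssim1$.

Let $\cS F$ solve $(\pt_t-\alpha\pt_z^2)v=F$ with our initial and boundary data.
The Dirichlet heat equation on $\RR_+$ has maximal regularity in the norm
$\|\cdot\|_{\tau,L^q}$ \cite[Chapter 6]{PS}. For small $T$, the commutator with
$\jz^3$ and the term $(\alpha-1)\pt_z^2$ are small perturbations. Hence $\cS$
satisfies the assumptions of Lemma \ref{lem-fix} with $f^0=v^0$. It preserves
tangent fields, because $x$ is only a parameter.

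We have $\|v\|_{L^\infty_z}\lesssim|v|_1$ and
$\|v_n\|_{L^\infty_z}\lesssim|v|_*$. So the right side of \eqref{PL} satisfies
\eqref{structure}, and Lemma \ref{lem-fix} gives a solution with
$\|v-v^0\|_\EE\lesssim1$. For $v-v^0$, the bounds \eqref{v1} follow from
\eqref{pointwise} and the Gagliardo-Nirenberg inequalities with
\[
\theta=\frac1{2q},\qquad\theta=\frac12+\frac1{2q},\qquad
\theta=\frac58+\frac1{2q}<\frac78 .
\]
The bounds \eqref{v2} follow from the case $\theta=1/2$ and the definition of $\EE$,
on the region $\ell\ge1/4$. We take $\rho_2=\rho/4$ and $T_2=T/16$, and use the
Cauchy estimates for the derivatives in $x$.
\end{proof}

\subsection{The approximate solution}

Let $\beta=B_\eps v$, with tangential part $\beta^x$ and normal component
$\beta^y$. Define
\[
b=\pt_\beta X,\qquad\pi^b=\eps\chi(y)\int_{y/\eps}^\infty c(v)\,dz .
\]
Then $\dv_Ab=0$, $b|_\Gamma=-U_0$, $b|_{t=0}=B_\eps v_0$ and
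$b\cdot\nabla_A=\pt_\beta$. From now on profiles are evaluated at $z=y/\eps$. By
\eqref{Beps} and \eqref{Xhol},
\begin{equation}\label{bform}
b=Gv+\eps G'(\Psi,\dv_\Gamma\Psi),\qquad G|_{y=0}=dX_0,
\end{equation}
where the matrices $G,G'$ and their time derivatives are bounded in $W^{2,q}_y$
and holomorphic in $x$. Since $y=\eps z$, \eqref{v1} gives
\begin{equation}\label{bbounds}
\begin{gathered}
|b-\tv|+|\beta^x-v|+|\beta^y|\lesssim\eps,\qquad|\beta^y-\eps v_n|\lesssim\eps y,\\
|\pt_y(b-\tv)|+|y\pt_yb|\lesssim t^{-1/2}.
\end{gathered}
\end{equation}
The same bounds hold for the tangential derivatives of these quantities.

The functions $b,\pi^b$ are supported in $\{y<\delta\}$. Evaluating them at
$(\phi_s(x),y)$ defines covariant families, which we denote by the same letters.

\begin{proposition}\label{prop-res}
For small $|s|$, the residual
\[
\cR=\pt_tb+b\cdot\nabla_A(U+b)-\nu\Delta_A(U+b)+\nabla_A\pi^b
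\]
is covariant and satisfies $\|\cR(s)\|_{T_2,\cW^0}\lesssim\eps$.
\end{proposition}

\begin{proof}
The term $\nu\Delta_AU$ is covered by \eqref{coef}. For the others take $s=0$.
Write $f\equiv g$ if $\|f-g\|_{T_2,L^q(0,\delta)}\lesssim\eps$ uniformly in
$x\in\Gamma_{\rho_2}$. By \eqref{v1} and \eqref{v2}, the functions
\[
yv,\quad y\pt_zv,\quad y\pt_tv,\quad y\pt_z^2v,\quad\eps\pt_t\Psi
\]
and their derivatives in $x$ are $\equiv0$. So is $\eps t^{-1/2}g$, for every $g$
bounded in $L^q_y$. Since $\nabla U$ and $\nabla_Ay$ are Lipschitz in $y$,
\eqref{bform} and \eqref{bbounds} give
\[
\pt_tb\equiv\pt_t\tv,\qquad\pt_\beta U\equiv\pt_vU_0,\qquad
\pt_\beta b\equiv\pt_v\tv+v_n\pt_z\tv,\qquad
\nabla_A\pi^b\equiv-c(v)\mathsf n .
\]
In $\Delta_A$, the coefficient of $\pt_y^2$ is $\alpha+O(y)$. The other terms have
bounded coefficients and at most one derivative in $y$, so they contribute
$O(\eps t^{-1/2})$ to $\nu\Delta_Ab$. Moreover,
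\[
|\nu\pt_y^2b-G\pt_z^2v|\lesssim\eps t^{-1/2}+\nu|\pt_y^2G|+\nu|\pt_y^2G'| .
\]
Therefore $\nu\Delta_Ab\equiv\alpha\pt_z^2\tv$, and
$\cR+\nu\Delta_AU\equiv\cR_0-c(v)\mathsf n=0$.

The function $\cR+\nu\Delta_AU$ is holomorphic in $x$ and supported where
$\chi_1=0$. Its value at parameter $s$ is obtained by evaluating it at
$(\phi_s(x),y)$; this holds for real $s$, hence for all $s$. Cauchy's formula and
Minkowski's inequality now give the bound in $\cW^0$.
\end{proof}

\section{Bilinear estimates}

We use the norms \eqref{NSnorms}. By \eqref{cov}, every covariant family
satisfies
\begin{equation}\label{tang}
\|\nabla_\Gamma w\|_\cC\lesssim|w|_* .
\end{equation}

\begin{proposition}\label{prop-bil}
Let $w,w'$ be covariant, with $\dv_Aw=0$ and $w|_\Gamma=0$. At each $(s,t)$,
\begin{align}
|\eps w\cdot\nabla_Aw'|_0&\lesssim|w|_1|w'|_*+|w|_*|w'|_1,\label{bil1}\\
|b\cdot\nabla_Aw+w\cdot\nabla_A(U+b)|_0&\lesssim t^{-1/2}|w|_*+|w|_1 .\label{bil2}
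\end{align}
\end{proposition}

\begin{proof}
Let $\Theta=Mw$, so that $w\cdot\nabla_A=J^{-1}\Theta\cdot\nabla$ and
$\dv\Theta=0$. In $\cC$ the last identity reads
$\pt_y(\mu\Theta^y)=-\dv_\Gamma(\mu\Theta^x)$. By \eqref{coef}, \eqref{mult} and
\eqref{tang},
\begin{equation}\label{normal}
\|\Theta^y\|_\cC+\|\pt_y\Theta^y\|_\cC\lesssim|w|_*,\qquad
\eps\big(\|\Theta^x\|_\cC+\|\pt_y\Theta^x\|_\cC\big)\lesssim|w|_1 .
\end{equation}
Then \eqref{prod} gives
\[
\|\Theta^y\,\eps\pt_yw'\|_\cC\lesssim|w|_*|w'|_1,\qquad
\|\eps\Theta^x\cdot\nabla_\Gamma w'\|_\cC\lesssim|w|_1|w'|_* .
\]
On $\{y>2\delta\}$ the algebra property bounds $\eps\Theta\cdot\nabla w'$ by
$|w|_0|w'|_1$. This proves \eqref{bil1}.

For \eqref{bil2}, first $|w\cdot\nabla_AU|_0\lesssim|w|_0$ by \eqref{coef}. The
other terms are supported in $\{y<\delta\}$, where $|\cdot|_0$ involves only
tangential derivatives. By \eqref{bbounds}, the operator $b\cdot\nabla_A$ has
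tangential coefficients $O(1)$ and normal coefficient $O(\eps)$. Hence
$|b\cdot\nabla_Aw|_0\lesssim|w|_*+|w|_1$. Finally,
\[
\Theta\cdot\nabla b=\Theta^x\cdot\nabla_\Gamma b+\frac{\Theta^y}y\,y\pt_yb .
\]
Apply Hardy's inequality to $\Theta^y$ and $\nabla_\Gamma\Theta^y$. With
\eqref{normal} and \eqref{bbounds}, it bounds this term by $t^{-1/2}|w|_*$.
\end{proof}

\section{Proof of the main theorem}

The field $\varpi=b+\eps w$ solves \eqref{NSL} with the data \eqref{data} provided
that
\[
w=\cS\Big(-\eps^{-1}\cR-b\cdot\nabla_Aw-w\cdot\nabla_A(U+b)
-\eps w\cdot\nabla_Aw\Big),
\]
where $\cS$ is given by Proposition \ref{prop-lin}. Fix $\rho$ small enough for
Propositions \ref{prop-lin} and \ref{prop-res}. Together with Proposition
\ref{prop-bil}, they verify the assumptions of Lemma \ref{lem-fix} on the space of
covariant families, with $K$ independent of $\nu$ and $T$. For some $T$ independent
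of $\nu$ we obtain a solution with $\|w-w^0\|_\EE\lesssim1$.

Now take $s=0$, where all fields are real, and decrease $T$. By \eqref{pointwise}
and \eqref{interp},
\begin{equation}\label{wbounds}
\begin{gathered}
\|w\|_{L^2}\lesssim1,\qquad\eps\|\nabla w\|_{L^2}\lesssim t^{-1/8},\\
\|w\|_{L^\infty}\lesssim\eps^{-1/q},\qquad
\eps\|\nabla w\|_{L^\infty}\lesssim\eps^{-1/q}t^{-3/8}.
\end{gathered}
\end{equation}
Hence $u^\nu=u^E+(b+\eps w)\circ X^{-1}$ solves \eqref{NS} and \eqref{data}. By
\eqref{v1}, \eqref{v2} and \eqref{wbounds}, it lies in the class described after
Theorem \ref{main}. The term $\eps w$ satisfies the three bounds in
\eqref{errors}.

It remains to compare $b$ with the Prandtl corrector. For small $T$, both vanish
at the points $X(t,x,y)$ with $y\ge2\delta$. For $y<2\delta$, let $(x',y')$ be the
coordinates of $X(t,x,y)$, and put $x''=X_0^{-1}(x')$ and $y''=j(t,x'')y'$. By
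\eqref{uP},
\[
u^P(t,x',y'/\eps)=\tv(t,x'',y''/\eps).
\]
The map $(x,y)\mapsto(x'',y'')$ is $O(t)$-close to the identity in $C^2$. It fixes
$\Gamma$, and $\pt_yy''=1$ on $\Gamma$. Therefore
\[
|x''-x|\lesssim ty,\qquad|y''-y|\lesssim ty^2,\qquad|\nabla(y''-y)|\lesssim ty .
\]
In particular $z''=y''/\eps$ is comparable to $z=y/\eps$, and
$|z''-z|\lesssim\eps tz^2$. By \eqref{v1}, the difference
$e=\tv(t,x'',z'')-\tv(t,x,z)$ satisfies
\[
|e|\lesssim\eps,\qquad
\eps|\nabla e|\lesssim\eps+(\eps t)^{1/4}t^{-5/8}\lesssim\eps^{1/4}t^{-1/2}.
\]
By \eqref{bbounds} and \eqref{v1}, the functions $b-\tv$ and
$(1-\chi(y'))\,\tv(t,x'',z'')$ are $O(\eps)$, with gradients $O(t^{-1/2})$. This
proves \eqref{errors}.

The gradient bound in \eqref{conseq} follows from \eqref{errors} and \eqref{v1}.
Since $\chi\sqrt\mu=1+O(\eps z)$, the corrector has $L^2(\Omega)$ norm
$\eps^{1/2}\|u^P\|_{L^2(\Gamma\times\RR_+)}+O(\eps^{3/2})$. This gives the second
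part of \eqref{conseq} and completes the proof of Theorem \ref{main}.\qed

\section{Necessity of tangential analyticity}

We prove Theorem \ref{sharp}. The notation of this section is independent of the
preceding ones. We work on $\TT\times\RR_+$, with coordinates $(x,z)$ and
$\curl w=\pt_zw_1-\pt_xw_2$. Norms without a subscript are $L^2$ norms.

\subsection{An unstable profile}

Suppose that $\operatorname{Im}c>0$ and that $g\not\equiv0$ solves
\begin{equation}\label{Ray}
\big((U-c)^2g'\big)'=(U-c)^2g,\qquad g(0)=g(\infty)=0 .
\end{equation}
This is Rayleigh's equation for the stream function $(U-c)ge^{ix}$. It says that
$-ic$ is an eigenvalue, with positive real part, of the linearized Euler operator
\[
Lw=-\mathbb P(U\pt_xw+w_2U'e_1),\qquad\curl Lw=-U\pt_x\curl w-U''w_2,
\]
where $\mathbb P$ is the Leray projector.

Let $U$ be supported in $(0,3)$, and solve the differential equation with $g(0)=0$
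and $g'(0)=1$. Then \eqref{Ray} holds exactly when $g'(3)+g(3)=0$. For
$U=\mathbf 1_{[1,2]}$, the continuity of $g$ and $(U-c)^2g'$ turns this condition
into
\[
S^2\xi^2+(C^2+SC)\xi+SC=0,\qquad\xi=\frac{(1-c)^2}{c^2},\quad S=\sinh1,\quad
C=\cosh1 .
\]
Both roots $\xi$ are negative, so there is a solution with $\operatorname{Im}c>0$.
Now mollify $U$. The system for $(g,(U-c)^2g')$ has coefficients $(U-c)^{\pm2}$,
which converge in $L^1(0,3)$, locally uniformly in $\operatorname{Im}c>0$. By
Hurwitz's theorem the zero persists. We fix such a profile
$U\in C_c^\infty(0,3)$.

\subsection{A Lyapunov functional}

Choose $0\le\varphi\in C_c^\infty(0,\infty)$, positive on the support of $U$, with
$|\varphi'|\le1$. Let $\cH$ be the Hilbert space of divergence-free fields, tangent
to the boundary, with norm $\|w\|_\cH^2=\|w\|^2+\|\varphi\curl w\|^2$. For real
$w\in\cH$ put
\[
\mathfrak p(w)=-\int U'w_1w_2-\int\varphi^2U''w_2\curl w .
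\]
This equals $\langle Lw,w\rangle_\cH$ when $w$ is smooth.

\begin{lemma}\label{lem-Lyap}
There are $\lambda>0$, finitely many signs $\sigma_i$ and real functions
$f_i\in C_c^\infty(\TT\times(0,\infty))$ such that, with
\[
l_i(w)=\int f_i\curl w,\qquad Q(w)=\|w\|_\cH^2+\sum_i\sigma_il_i(w)^2,
\]
every real $w\in\cH$ satisfies
\begin{equation}\label{Lyap}
2\mathfrak p(w)+2\sum_i\sigma_il_i(w)l_i(Lw)\le
2\lambda Q(w)-\frac\lambda2\|w\|_\cH^2 .
\end{equation}
Moreover, $Q(w_*)<0$ for some
$w_*=\nabla^\perp\operatorname{Re}(e^{ix}f(z))$ with $f\in C_c^\infty(0,\infty)$.
\end{lemma}

\begin{proof}
Complexify, and split $\cH=\bigoplus_j\cH_j$ into Fourier modes in $x$. The
operator $L$ restricts to a bounded operator $L_j$ on $\cH_j$, and $L_0=0$. By
interior elliptic regularity, restriction to the support of $U$ is compact from
$\cH$ to $L^2$. So $\mathfrak p$ is a compact form. Consequently $L_j+L_j^*$ is
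compact, and its norm tends to $0$ as $|j|\to\infty$.

Off the imaginary axis, the spectrum of $L_j$ therefore consists of isolated
eigenvalues of finite multiplicity. Choose $\lambda>0$ smaller than the real part
of the eigenvalue of $L_1$ found above, and different from the real parts of all
eigenvalues of all $L_j$. Let $\Pi_\pm$ be the spectral projections of $L_j-\lambda$
for the right and left half-planes, and define
\[
\langle S_jw,w\rangle_\cH=2\lambda\int_0^\infty
\Big(\|e^{t(L_j-\lambda)}\Pi_-w\|_\cH^2-\|e^{-t(L_j-\lambda)}\Pi_+w\|_\cH^2\Big)dt .
\]
Then
\[
2\operatorname{Re}\langle S_j(L_j-\lambda)w,w\rangle_\cH
=-2\lambda\big(\|\Pi_-w\|_\cH^2+\|\Pi_+w\|_\cH^2\big)\le-\lambda\|w\|_\cH^2 .
\]
For $j=0$ and for large $|j|$ we take $S_j=I$ instead, which satisfies the same
inequality.

For the remaining $j$, the operator $S_j-I$ is compact, because $\Pi_+$ has finite
rank and $e^{tL_j}$ is a compact perturbation of a unitary operator. If $j\ne0$, a
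curl-free element of $\cH_j$ is zero. So the functionals
$w\mapsto\int e^{-ijx}h(z)\curl w$, with $h\in C_c^\infty(0,\infty)$, are dense in
the dual of $\cH_j$. We can thus approximate the form of $S_j-I$ in norm by a finite
signed sum of squares of such functionals. As $L_j$ is bounded, the inequality
persists with $\lambda/2$ on the right. Pairing $j$ with $-j$ and summing gives
\eqref{Lyap}.

Finally, $S_1$ is negative at the unstable eigenfunction, and so is its
approximation. Cutting off the stream function near $z=0$ and $z=\infty$ changes
the eigenfunction arbitrarily little in $\cH$. This gives $w_*$.
\end{proof}

\subsection{Proof of Theorem \ref{sharp}}

Let $\eps=1/N$, and use the variables $\tau=Nt$, $x=N\theta$ and $z=N\log r$, so
that $r=e^{\eps z}$. Both solutions are smooth, global and invariant under the
rotation by $2\pi/N$. Write
\[
\bar u^\nu=r\,a(\tau,z)e_\theta,\qquad
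u^\nu-\bar u^\nu=r^{-1}(w_1e_\theta+w_2e_r),
\]
\[
\bar\omega=\pt_za+2\eps a,\qquad\omega=r^{-2}\curl w .
\]
The field $w$ is divergence free on $\TT\times\RR_+$, vanishes at $z=0$, and equals
$\pm\eta w_*$ at $\tau=0$. The physical vorticities of $\bar u^\nu$ and
$u^\nu-\bar u^\nu$ are $N\bar\omega$ and $N\omega$, and
\begin{equation}\label{vort}
r^2(\pt_\tau+a\pt_x)\omega+w\cdot\nabla(\omega+\bar\omega)=\eps\Delta\omega .
\end{equation}

Let $\Sigma=\TT\times[0,z_0]$ contain the supports of $\varphi$ and the $f_i$. On
$\Sigma$ we have $r=1+O(\eps)$. As a function of $t$ and $(r-1)/\eps$, the speed
$h=ra$ solves
\[
\pt_th=h''+\frac\eps rh'-\frac{\eps^2}{r^2}h,
\]
with zero boundary value and initial value $U$. The maximum principle, applied to
$\pt_th$ and $\pt_t^2h$, gives $\|h-U\|_{C^2}\lesssim t$. Hence
\begin{equation}\label{base}
\|\pt_za-U'\|_{L^\infty(\RR_+)}+\|a-U\|_{C^2(\Sigma)}\lesssim t+\eps .
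\end{equation}

The energy identity for $u^\nu-\bar u^\nu$, and \eqref{vort} tested against
$\varphi^2\omega$ and $f_i$, read
\begin{align*}
\frac12\frac d{d\tau}\|w\|^2+\eps\|r\omega\|^2&=-\int\pt_za\,w_1w_2,\\
\frac12\frac d{d\tau}\|r\varphi\omega\|^2+\eps\|\nabla(\varphi\omega)\|^2
&=\eps\|\varphi'\omega\|^2-\int\varphi^2\pt_z\bar\omega\,w_2\omega
+\int\varphi\varphi'w_2\omega^2,\\
\frac d{d\tau}l_i(w)&=l_i(Lw)+O(t+\eps)\|w\|+\int\omega\,w\cdot\nabla f_i .
\end{align*}
In the last line we integrated by parts and used \eqref{base}. The term
$\eps\|\varphi'\omega\|^2$ is absorbed by $\eps\|r\omega\|^2$. To estimate the two
nonlinear terms, set
\[
\gamma(\tau)=\min\big\{\|\omega\|_{L^\infty(\Sigma)},\
\eps^{-1/2}\|w\|_{L^\infty(\Sigma)}\big\}.
\]
The product $w\curl w$ is the divergence of a quadratic expression in $w$.
Estimating it either directly or after integration by parts gives
$|\int\omega\,w\cdot\nabla f_i|\lesssim\gamma\|w\|$. Next,
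$|\int\varphi\varphi'w_2\omega^2|$ is at most
$\|\omega\|_{L^\infty(\Sigma)}\|w\|\|\varphi\omega\|$. It is also at most
\[
\|w\|_{L^\infty(\Sigma)}\int r^{-2}\varphi\omega\curl w\lesssim
\|w\|_{L^\infty(\Sigma)}\|w\|\big(\|\nabla(\varphi\omega)\|+\|\varphi\omega\|\big).
\]
Whichever quantity realizes $\gamma$, this term is therefore bounded by
\[
\eps\|\nabla(\varphi\omega)\|^2+C(\gamma+\gamma^2)\|w\|_\cH^2 .
\]

Let $Q_\eps=\|w\|^2+\|r\varphi\omega\|^2+\sum_i\sigma_il_i(w)^2$, which equals
$Q(w)+O(\eps)\|w\|_\cH^2$. Combining the three identities with \eqref{base} and
\eqref{Lyap}, we get
\[
\frac{dQ_\eps}{d\tau}\le2\lambda Q_\eps
+\Big(C(t+\eps+\gamma+\gamma^2)-\frac\lambda2\Big)\|w\|_\cH^2 .
\]
Choose $c_0>0$ so that the bracket is negative when $t,\eps,\gamma\le c_0$. For
large $N$ we have $Q_\eps(0)\le-c_1\eta^2$, with $c_1=-Q(w_*)/2>0$. As long as
$t\le c_0$ and $\gamma\le c_0$, it follows that
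\[
c_1\eta^2e^{2\lambda\tau}\le-Q_\eps(\tau)\le\sum_il_i(w)^2\lesssim\gamma^2\le c_0^2 .
\]
This is impossible at $\tau=C\log(1/\eta)$ if $C$ is large. At that time $t\le c_0$,
provided $\eta\ge e^{-cN}$ with $c\le c_0/C$. Hence $\gamma>c_0$ at some
$\tau\le C\log(1/\eta)$. In the original variables this is \eqref{fail}.\qed

\end{document}
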